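# The Glass Transition of Parallel Tempering in the Mean-Field Potts Glass

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the temperature at which parallel tempering stops producing new equilibrium configurations of the fully connected Potts glass with $q\ge5$ states. It is the dynamical (mode-coupling) temperature $T_d$. Above $T_d$, single spin flips decorrelate the system in a number of sweeps that stays bounded as the size $N$ grows. Round trips from above $T_d$ to any lower temperature take a time exponential in $N$, whatever the ladder of temperatures, the exchange rule and the exchange time. In an interval just below $T_d$ we also find the exact plateau of the time-averaged spin autocorrelation, and show that tempering cannot lower it on any subexponential time scale. The results are proved for equilibrated runs and include the 10-state model.

## 1 Introduction

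Simulations of glassy systems are limited by the time needed to produce independent equilibrium configurations. Parallel tempering (PT) [1] tries to shorten this time by letting cold configurations visit high temperatures. Kob, Brangian, Stühn and Yamamoto [2] tested it on two structural glasses and on the fully connected 10-state Potts glass. They found a speedup of order 100, growing upon cooling. They also expected a temperature $T_{g,PT}$ below which PT itself fails. Its value, and its dependence on system size and exchange time, were left open.

Later work has suggested that the gain is limited. De Michele and Sciortino found no acceleration of the slow configurational degrees of freedom of a model liquid [3]. Sarlat *et al.* saw PT fail below the dynamical transition of the random orthogonal model, and Machta analyzed its failure on a golf-course landscape [4]. Slow mixing of tempering has been proved for models with a first-order transition, such as the Potts ferromagnet [5]. That mechanism is absent at the dynamical transition of a glass, where the free energy is analytic.

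For spin glasses the closest rigorous results concern shattering and slow mixing of $p$-spin models at one fixed temperature [6]. They apply, for example, at large $p$ or near a discontinuous static transition. They do not exclude an escape through other temperatures. For the Potts glass, the high-temperature free energy has been obtained by a second moment argument [7], while $T_d$ has been known from mean-field calculations [8,9].

Here we prove that $T_{g,PT}=T_d$ for the Potts glass with any $q\ge5$. The physical picture is that of the Franz–Parisi potential and of following states in temperature [10]. We use planting [11], Guerra's interpolation in the form of El Alaoui and Krzakala [12], Bolthausen's iteration and Subag's bands [13], and pinning [14]. Our use of slow functions is close in spirit to Ref. [15]. The main new step compares two equilibrium configurations at different temperatures, each serving as reference for the other. We first describe the algorithm and the model, and then state and prove the results.

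## 2 The parallel tempering algorithm

Let $\mu_s\propto e^{-sH}$ be the Gibbs measure at inverse temperature $s$. We allow the following general form of PT.

1. There are $M$ levels with arbitrary inverse temperatures $\beta_1,\dots,\beta_M\ge0$. They may depend on $N$ and on the couplings. Each level holds one configuration.
2. At each level every spin proposes a uniformly random state at rate one, and the proposal is accepted by the Metropolis rule.
3. At prescribed times the configurations are permuted among the levels, by any random rule that preserves $\bigotimes_j\mu_{\beta_j}$. Detailed balance is not required.
4. The run starts from $\bigotimes_j\mu_{\beta_j}$. As in Ref. [2], we thus measure efficiency after equilibration.

A *replica* is a configuration followed through the permutations. The *size* of a run is the largest of $M$, its duration and its number of exchange steps. For $M=1$ we recover the Metropolis dynamics.

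For a replica we consider the autocorrelation of Ref. [2] and its time average,
$$
C(t,t')=\frac1{N(q-1)}\sum_i\big(q\delta_{\sigma_i(t)\sigma_i(t')}-1\big),\qquad \bar C(t)=\frac1{t^2}\int_0^t\!\!\int_0^tC(t_1,t_2)\,dt_1dt_2 .
$$
We define $T_{g,PT}$ as the infimum of the $T_*$ such that, for every $T>T_*$, some run of size $e^{o(N)}$ achieves $\mathbb E\bar C\to0$ for the replica that starts at $T$.

## 3 Model and Details of the Analysis

Let $q\ge5$ and $d=q-1$. We represent the states by the set $\mathcal V\subset\mathbb R^d$ of simplex vectors with $v\cdot w=q\delta_{vw}-1$, so that
$$
(v\cdot w)^2=d+(q-2)\,v\cdot w. \tag{1}
$$
A configuration $\sigma\in\mathcal V^N$ is an $N\times d$ matrix. Its magnetization is $\bar\sigma=N^{-1}\sum_i\sigma_i$, and overlaps are $R(\sigma,\tau)=\sigma^{\sf T}\tau/N$. Note that $R(\sigma,\sigma)=I+O(|\bar\sigma|)$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the Frobenius product and norm. The Hamiltonian is
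$$
H(\sigma)=-\tfrac12\sum_{i,j}J_{ij}\,\sigma_i\cdot\sigma_j,\qquad J_{ij}=G_{ij}+J_0/N,\qquad J_0=3-q,
$$
where $G$ is a GOE matrix with off-diagonal variance $1/N$. The diagonal only adds a constant. This is the model of Refs. [2,16] with $N$ in place of $N-1$, a change that affects none of the estimates.

We measure energy by $b(\sigma)=-2H(\sigma)/(Nd)$. Constants $K$ and $c>0$ do not depend on $N$ or on the run, and $N$ is always large. *Overwhelming* probability means at least $1-e^{-cN}$. For example, $\|G\|_{\rm op}\le3$ with overwhelming probability, and then one flip changes $b$ by $O(N^{-1/2})$.

**The single-spin problem.** Let $v$ be uniform on $\mathcal V$ and $z$ standard Gaussian. For a matrix $\Lambda\succeq0$ put $Y_\Lambda=\Lambda v+\Lambda^{1/2}z$. Let $\eta$ and $\Gamma$ be the conditional mean and covariance of $v$ given $Y_\Lambda$. With "av" the uniform average over $\mathcal V$, set
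$$
\psi(\Lambda)=\mathbb E\log\operatorname{av}_w e^{w\cdot Y_\Lambda-w\cdot\Lambda w/2},\qquad F(\Lambda)=\mathbb E\,\eta\eta^{\sf T}.
$$
We use the following standard facts on Gaussian channels [17]:

- The mutual information of $v$ and $Y_\Lambda$ is $\frac12\operatorname{tr}\Lambda-\psi(\Lambda)$.
- $\nabla\psi=F/2$, and $F\preceq I$ is increasing in the matrix order.
- The Hessian of $\psi$ in a symmetric direction $X$ is $\frac12\mathbb E\operatorname{tr}(X\Gamma X\Gamma)\ge0$.

For $\Lambda=xI$ the conditional law of $v$ given $Y_\Lambda=y$ is proportional to $e^{w\cdot y}$. We write $\eta(y)$ for its mean, so that $\Gamma=\nabla\eta$. By permutation symmetry,
$$
F(xI)=f(x)I,\qquad \mathbb E\Gamma=(1-f(x))I,\qquad\mathbb E\Gamma^2=f'(x)I,
$$
where $f<1$ is analytic for $x>0$. Let $m(\beta)$ be the largest solution of
$$
m=f(\beta^2m), \tag{2}
$$
and define
$$
\beta_d^{-2}=\sup_{x>0}\frac{f(x)}x,\qquad \beta_c^{-2}=\sup_{\Lambda\succeq0,\ \Lambda\ne0}\frac{4\psi(\Lambda)}{\|\Lambda\|^2},\qquad \phi_\beta(Q)=\psi(\beta^2Q)-\frac{\beta^2}4\|Q\|^2 .
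$$
Thus $m(\beta)=0$ for $\beta<\beta_d$ and $m(\beta)>0$ for $\beta>\beta_d$. Equation (2) is the mean-field equation for the dynamical transition. For $q=10$ its published numerical solution is $T_d=1/\beta_d=1.142$ [9]. If the second supremum is attained at a multiple of $I$, then $1/\beta_c$ is the static temperature $1.131$ of Ref. [9]. We do not need this assumption.

**Lemma 1.**

(i) $0<\beta_d<\beta_c<1$.

(ii) With $m=m(\beta)$, we have $\phi_\beta(mI+Q)<\phi_\beta(mI)$ for all nonzero $Q\succeq0$.

(iii) All but finitely many $\beta\in(\beta_d,\beta_c)$ satisfy $\kappa(\beta):=\beta^2f'(\beta^2m(\beta))<1$. We call these *regular*. For $s$ near a regular $\beta$, the function $m(s)$ is smooth, and $m(s)I$ is the unique maximizer of $\phi_s$ in a fixed neighborhood of $m(\beta)I$. The value $\phi_*(s)=\phi_s(m(s)I)$ satisfies $\phi_*'(s)=sd\,m(s)^2/2>0$.

*Proof.* Put $Q'=F(\beta^2Q)$. Convexity of $\psi$ gives
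$$\phi_\beta(Q')\ge\phi_\beta(Q)+\tfrac{\beta^2}4\|Q'-Q\|^2 .$$
The map $Q\mapsto Q'$ is monotone, and its iterates from $I$ decrease to $mI$. Hence every fixed point is $\preceq mI$, and the iterates from any $Q\succeq mI$ converge to $mI$. This proves (ii).

By (1), $\operatorname{tr}\Gamma^2=d+(q-4)|\eta|^2+O(|\eta|^3)$, so $f(x)=x+\frac{q-4}2x^2+o(x^2)$. Hence $\beta_d>0$ and $\beta_c<1$. Since $\psi(\Lambda)\sim\|\Lambda\|^2/4$ near zero and $\psi\le\frac12\operatorname{tr}\Lambda$, the supremum defining $\beta_c$ is attained. So $\phi_{\beta_c}(Q_0)=0$ for some $Q_0\neq0$.

Choose a small sphere around $0$ on which $\phi_\beta\le-c$ for all $\beta$ near $\beta_c$. For $\beta$ slightly below $\beta_c$ we have $\phi_\beta(Q_0)>-c$, so $\phi_\beta$ has a local maximum $Q$ outside the sphere. The derivative there in the direction $Q'-Q$ is $\frac{\beta^2}2\|Q'-Q\|^2$. Thus $Q$ is a nonzero fixed point, and $m(\beta)>0$. This proves (i).

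At the largest root of (2) we have $\kappa\le1$. Equality makes $\beta^2m$ a critical point of the nonconstant analytic function $f(x)/x$ in the compact interval $[\beta_d^2m(\beta_d),1]$. This happens for finitely many $\beta$. Otherwise the implicit function theorem continues the root, and by compactness no larger root appears nearby. Finally $\operatorname{tr}(X\Gamma X\Gamma)\le\operatorname{tr}(X^2\Gamma^2)$, so the Hessian of $\phi_\beta$ at $mI$ is at most $-\frac{\beta^2}2(1-\kappa)\|X\|^2$. The rest of (iii) follows. ∎

**Planting.** We need a slightly larger family of systems. Fix $x\ge0$ and fields $y_1,\dots,y_N$ whose empirical law converges to that of $Y_{xI}$. Let $p_y$ be the law of $w-\eta(y)$ when $w\in\mathcal V$ has probability proportional to $e^{w\cdot y}$, and let $p=\bigotimes_i p_{y_i}$. The case $x=0$, $y_i=0$ is the uniform measure on $\mathcal V^N$.

The process $X_G(\xi)=\frac12\langle\xi,G\xi\rangle$ has covariance $\frac N2\|R(\xi,\xi')\|^2$. Therefore
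$$
L_s(\xi)=\exp\big(sX_G(\xi)-\tfrac14s^2N\|R(\xi,\xi)\|^2\big)
$$
has mean one. The *planted law at $s$* has density $L_s(\xi^*)$ with respect to $p\otimes{\rm GOE}$. Under it $\xi^*\sim p$ and $G=A+s\,\xi^*\xi^{*\sf T}/N$, with $A$ an independent GOE matrix.

For $\|R\|\le4d$, which covers all possible overlaps, define the smoothed Franz–Parisi potential
$$
V(\xi^*,s',R)=\frac1N\log\int L_{s'}(\xi)\,e^{-8dN\|R(\xi,\xi^*)-R\|}\,dp(\xi).
$$
With $Y=Y_{xI}$ and $\zeta\sim p_Y$, put
$$
\gamma(Q,\Lambda)=\mathbb E\log\int e^{w\cdot(\Lambda\zeta+Q^{1/2}z)-w\cdot Qw/2}\,dp_Y(w),\qquad
\Phi_s(R)=\gamma\big(s^2(RR^{\sf T})^{1/2},s^2R\big)-\tfrac{s^2}4\|R\|^2 .
$$
The chain rule for mutual information gives
$$
\psi_x(\Lambda):=\gamma(\Lambda,\Lambda)=\psi(xI+\Lambda)-\psi(xI)-\tfrac12f(x)\operatorname{tr}\Lambda. \tag{3}
$$

**Lemma 2.** Let $s,s'$ lie in a compact subset of $(0,1]$ and let $\epsilon>0$. Under the planted law at $s$, with overwhelming probability and uniform constants,
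$$
V(\xi^*,s',R)\le\Phi_s(R)+K(s'-s)^2+\epsilon\qquad\text{for all } s',R. \tag{4}
$$
Moreover, with $|R|=(R^{\sf T}R)^{1/2}$,
$$
\Phi_s(R)\le\psi_x(s^2|R|)-\tfrac{s^2}4\|R\|^2. \tag{5}
$$
If $x=0$ and $R$ is close to a given positive multiple of $I$, equality in (5) forces $R=|R|$.

*Proof.* Set $\Lambda=s^2R$, $Q=s^2(RR^{\sf T})^{1/2}$ and $R_1=R(\xi,\xi^*)$. We have $s'X_G=s'X_A+\frac12ss'N\|R_1\|^2$, and
$$
\tfrac12ss'\|R_1\|^2-8d\|R_1-R\|\le\tfrac12ss'\|R\|^2+\langle\Lambda,R_1-R\rangle .
$$
Now interpolate between the Gaussian processes $s'X_A(\xi)$ and $\sum_i\xi_i\cdot Q^{1/2}z_i$, always subtracting half the variance. By Gaussian integration by parts, the derivative of the mean free energy is the average over two replicas of
$$
-\tfrac14s'^2\|R(\xi,\xi')\|^2+\tfrac12\langle Q,R(\xi,\xi')\rangle\le\frac{\|Q\|^2}{4s'^2}.
$$
The decoupled free energy is an average of bounded independent functions of the $\xi_i^*$. By Hoeffding's inequality it concentrates at $\gamma(Q,\Lambda)$. Gaussian concentration in $A$ then bounds $V$, up to $\epsilon$, by
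$$
\gamma(Q,\Lambda)+\Big(-s^2+\frac{ss'}2+\frac{s^4}{4s'^2}\Big)\|R\|^2=\Phi_s(R)+\frac{s(2s'+s)(s'-s)^2}{4s'^2}\|R\|^2 .
$$
For $\|A\|_{\rm op}\le3$, $V$ is Lipschitz in $(s',R)$, so a finite net gives (4).

For (5) we may assume by continuity that $R$ is invertible. Given $Y$, let $P_1$ and $P_2$ be the laws of $\Lambda\zeta+Q^{1/2}z$ and $Q\zeta+Q^{1/2}z$. In terms of the relative entropy $D$,
$$
\gamma(Q,\Lambda)=\mathbb E\,D(P_1\|\mathcal N(0,Q))-\mathbb E\,D(P_1\|P_2).
$$
The first term is $\psi_x(\Lambda^{\sf T}Q^{-1}\Lambda)=\psi_x(s^2|R|)$. For $x=0$ the second vanishes only if the orthogonal polar factor of $R$ permutes $\mathcal V$. If that factor is close to $I$, it must equal $I$. ∎

**Lemma 3.** Suppose that $0<s<1$ and $\psi_x(\Lambda)<\|\Lambda\|^2/(4s^2)$ for all nonzero $\Lambda\succeq0$. Let $G$ be GOE, and let $\omega(\xi)\in[0,1]$ be a weight independent of $G$ with $\int\omega\,dp\ge c_0>0$. Put $Z_\omega=\int\omega L_s\,dp$. Then for each $\epsilon>0$, $|\log Z_\omega|\le\epsilon N$ with overwhelming probability. The overlap of two independent samples from $\omega L_sp/Z_\omega$ tends to zero in probability. The same holds along any sequence $s_N\to s$.

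*Proof.* Let $Z=\int L_s\,dp$, and let $Z^\delta(\xi^*)$ be the part of this integral with $\|R(\xi,\xi^*)\|\ge\delta$. Apply Lemma 2 on a fine net of overlaps. Under the planted law, $Z\le e^{\epsilon N}$ and $Z^\delta(\xi^*)\le e^{-cN}$ with overwhelming probability.

The first bound says that, for GOE disorder, $\mathbb E[Z_\omega;Z\le e^{\epsilon N}]\ge c_0/2$. Hence $\mathbb P(Z_\omega\ge c_0/4)\ge\frac14c_0e^{-\epsilon N}$. As $\epsilon$ is arbitrary, Gaussian concentration of $\log Z_\omega$ gives the lower bound. Markov's inequality gives the upper bound.

The second bound says that $\mathbb E\int L_s\mathbf 1\{Z^\delta>e^{-cN}\}dp\le e^{-cN}$. So with high probability two samples have overlap at least $\delta$ with probability at most $2e^{-cN/2}/Z_\omega$, which tends to zero. All constants are locally uniform in $s$. ∎

We return to the Potts glass. By (1),
$$
e^{Nd(sb(\sigma)/2-s^2/4)}=\omega_s(\sigma)L_s(\sigma),\qquad \omega_s=e^{-a_sN|\bar\sigma|^2/2},\qquad a_s=s(q-3)-\tfrac12s^2(q-2). \tag{6}
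$$
Here $a_s>0$ for $0<s\le1$, and $\int\omega_s\,dp\ge e^{-a_sd/2}$ by Jensen's inequality. Thus $\mu_s=q^{-N}\omega_sL_s/Z_{\omega_s}$, and Lemma 3 applies for $0<s<\beta_c$. It follows that an event of exponentially small planted probability also has exponentially small probability under $\mathbb E\mu_s$. In particular,
$$
\mathbb E\,\mu_s\big(|\bar\sigma|>\epsilon\ \text{ or }\ |b(\sigma)-s|>\epsilon\big)\le e^{-cN}\qquad(0<s<\beta_c). \tag{7}
$$

## 4 Results

Probabilities below refer to both the couplings and the run.

**Theorem.** *Let $q\ge5$.*

*(a) For $0<\beta<\beta_c$ and every sequence $t_N\to\infty$, the Metropolis dynamics at $\beta$ satisfies $\limsup_N\mathbb E\bar C(t_N)\le m(\beta)$. For $T>T_d$ this bound is zero.*

*(b) For every regular $\beta\in(\beta_d,\beta_c)$ and $\delta>0$ there is $c>0$ such that, in every PT run of size at most $e^{cN}$, with probability at least $1-e^{-cN}$, a replica that starts at $\beta$ has $\bar C(t)\ge m(\beta)-\delta$ throughout the run.*

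*(c) If the interval $(\beta',\beta'')$ meets $(\beta_d,\beta_c)$, there is $c>0$ such that, in every PT run of size at most $e^{cN}$, with probability at least $1-e^{-cN}$, no replica visits both a level $\beta_j\le\beta'$ and a level $\beta_j\ge\beta''$.*

*In particular, $T_{g,PT}=T_d$.*

Parts (a) and (b) match. At a regular temperature and for $1\ll t\le e^{o(N)}$, the Metropolis dynamics has $\mathbb E\bar C(t)\to m(\beta)$, and no tempering scheme of subexponential size does better. Part (c) with $\beta'=\beta_d$ covers every $T<T_d$. We treat the Metropolis dynamics first and then turn to tempering.

### Relaxation of the Metropolis dynamics

We allow couplings with mean $J_0/(N+r)$ and variance $1/(N+r)$ for any fixed integer $r$. This class is closed under removing spins. It only rescales $\beta$ and $J_0$ by $1+O(1/N)$, so in all its members the magnetization and the two-replica overlap tend to zero, by Lemma 3 and (7).

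For a unit vector $u$ put $\varrho_u(t)=u\cdot R(\sigma(0),\sigma(t))u$. Call $\lambda$ *admissible* if, for all $r$, $u$, $\delta>0$ and $t_N\to\infty$,
$$
\mathbb P\big(|\varrho_u(t_N)|>\lambda+\delta\big)\to0 .
$$
By a diagonal argument, this is the same as letting first $N\to\infty$ and then $t\to\infty$. The value $1$ is admissible because $R(\sigma,\sigma)\to I$.

We show that if $\lambda$ is admissible, then so is $f(\beta^2\lambda)$. The iterates from $1$ decrease to $m(\beta)$. Since $C=\operatorname{tr}R/d$, this gives (a).

Fix an even $n$. Write a configuration as $(\tau,\sigma)$, where $\tau$ consists of the first $n$ spins and $\sigma$ is the bulk. Let $P_t$ be the Metropolis semigroup and $(\cdot,\cdot)$ the scalar product of $L^2(\mu_\beta)$. Put $O=\prod_{j\le n}u\cdot\tau_j$ and $g=P_{t_N}O$. Exchangeability of the sites gives
$$\mathbb E\varrho_u(t_N)^n=\mathbb E(O,g)+O(1/N).$$
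By Markov's inequality and $n\to\infty$, it suffices to prove
$$
\limsup_N\mathbb E(O,g)\le f(\beta^2\lambda)^n. \tag{8}
$$

*Step 1: removing $n$ spins.* Let $\mu'$ be the Gibbs measure of the bulk alone, and let $h_j(\sigma)=\beta\sum_{i>n}J_{ji}\sigma_i$. Then $\mu_\beta=q^{-n}\mu'w/\mathcal Z$, where
$$
w(\tau,\sigma)=\exp\Big(\sum_{j\le n}\tau_j\cdot h_j(\sigma)-\tfrac12n\beta^2d+\beta\sum_{j<l\le n}J_{jl}\,\tau_j\cdot\tau_l\Big).
$$
Let $\mathbb Q$ be the law under which $\tau$ is uniform and $\sigma\sim\mu'$. Jensen's inequality in $\tau$ gives $\mathcal Z\ge e^{-n\beta^2d/2}$, and $\mathbb E_{\mathbb Q}w^2\le K$. So events of vanishing $\mathbb Q$-probability have vanishing true probability.

Let $\nu$ be a measure on the bulk that is independent of the first $n$ rows of $J$. Let $a$ be its barycenter and $Q=R(a,a)$. The centered parts $y_j$ of the $h_j(a)$ are independent Gaussians of covariance $\beta^2Q$, up to a factor $1+O(1/N)$. Define
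$$w_a(\tau)=\prod_je^{\tau_j\cdot y_j-\beta^2\tau_j\cdot Q\tau_j/2}.$$
Averaging over the first $n$ rows gives
$$\mathbb E_{\rm rows}\,w(\tau,\sigma)w(\tau,\sigma')=\exp\Big(\beta^2\sum_j\tau_j\cdot R(\sigma,\sigma')\tau_j+O(|\bar\sigma|+|\bar\sigma'|+1/N)\Big).$$
The same formula holds with $w_a$ in place of either factor and $a$ in place of its argument. Expanding the square yields
$$
\mathbb E_{\rm rows}\big(\nu[w(\tau,\cdot)]-w_a(\tau)\big)^2\le K\,\nu^{\otimes2}\big[\|R(\sigma,\sigma')-Q\|+|\bar\sigma|\big]+K/N. \tag{9}
$$
Taking $\nu=\mu'$ shows that $\mathcal Z\to1$ in probability.

*Step 2: slow functions survive the removal.* Let $\sigma^\theta$ be obtained from $\sigma$ by running the dynamics of the bulk alone for a fixed time $\theta$. Fix any $\tau^0$. We claim that
$$
g(\tau,\sigma)-g(\tau^0,\sigma^\theta)\to0\quad\text{in probability.} \tag{10}
$$
The Dirichlet form $\mathcal E$ of the Metropolis dynamics gives each edge a conductance proportional to the smaller of its two Gibbs weights. The function $g$ is bounded, and $\mathcal E(g)\le K/t_N$.

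Put $\chi=\min\{1,(2-|h|/L)_+\}$, where $h=(h_1,\dots,h_n)$. With high probability, $w/\mathcal Z\ge c_L$ on all edges that touch the support of $\chi$. The edges that change $\tau$ therefore show that $g(\tau,\sigma)-g(\tau^0,\sigma)\to0$ in $\mathbb Q$-probability on $\{|h|\le L\}$.

For the bulk Dirichlet form $\mathcal E'$ and $\tilde g=\chi\,g(\tau^0,\cdot)$, the remaining edges give
$$
\mathcal E'(\tilde g)\le K_L\,\mathcal E(g)+\frac K{L^2}\sum_{j\le n}\sum_iJ_{ji}^2\le\frac K{L^2}+o(1).
$$
Given $J$, the mean square of $\tilde g(\sigma^\theta)-\tilde g(\sigma)$ under $\mathbb Q$ is at most $2\theta\mathcal E'(\tilde g)$. Also $\mathbb Q(|h|>L)\le K/L^2$ at both $\sigma$ and $\sigma^\theta$. Letting $N\to\infty$ and then $L\to\infty$ proves (10).

Let $U$ be any observation that includes $\sigma^\theta$. By (10) and the Cauchy–Schwarz inequality,
$$\mathbb E(O,g)\le\big(\mathbb E\,\mathbb E[O|U,J]^2\big)^{1/2}\big(\mathbb E(g,g)\big)^{1/2}+o(1).$$
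Reversibility gives $(g,g)\le(O,g)$. Hence
$$
\mathbb E(O,g)\le\mathbb E\,\mathbb E[O|U,J]^2+o(1). \tag{11}
$$

*Step 3: pinning.* Let $U$ consist of $\sigma^\theta$ and the values of $\sigma$ at $k$ random sites, with $k$ uniform on $\{0,\dots,\ell-1\}$. Let $\nu$ be the conditional law of $\sigma$ given $U,J$ under $\mathbb Q$. By the chain rule, the mutual information under $\nu$ of two randomly chosen spins is on average at most $(\log q)/\ell$. Pinsker's inequality then gives
$$
\mathbb E\,\nu^{\otimes2}\|R(\sigma,\sigma')-Q\|\le K\ell^{-1/4}.
$$
Let $\nu_0$ be the conditional law given only $\sigma^\theta,J$. By reversibility, two samples from $\nu_0$ are distributed as two bulk configurations a time $2\theta$ apart. For any event $\mathcal A$, summing over the pinned values $\alpha$ gives
$$
\mathbb E\nu^{\otimes2}(\mathcal A)\le\mathbb E\sum_\alpha\min\Big\{\nu_0(\alpha),\frac{\nu_0^{\otimes2}(\mathcal A)}{\nu_0(\alpha)}\Big\}\le q^\ell\big(\mathbb E\nu_0^{\otimes2}(\mathcal A)\big)^{1/2}.
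$$
Now use that $\lambda$ is admissible, on a finite net of unit vectors. Since $Q=\nu^{\otimes2}[R]$, we get $Q\preceq(\lambda+\delta)I$ with probability tending to one, as $N\to\infty$ and then $\theta\to\infty$.

*Step 4: the single-spin problem.* By Bayes' rule, the right side of (11) is
$$
\mathbb E_{\mathbb Q}\,\frac{(\operatorname{av}_\tau O\,\nu[w])^2}{\mathcal Z\operatorname{av}_\tau\nu[w]} .
$$
The map $(x,y)\mapsto x^2/y$ is Lipschitz on $|x|\le Ky$. By (9) we may therefore replace $\nu[w]$ by $w_a$, and $\mathcal Z$ by $1$, with error $K\ell^{-1/8}+o(1)$. The expression then factorizes over $j$ and becomes $\mathbb E(u\cdot F(\beta^2Q)u)^n$. Use the monotonicity of $F$, and let $N$, $\theta$ and $\ell$ tend to infinity in this order. This gives (8) and proves (a). ∎

### The state around an equilibrium configuration

Fix a regular $\beta$ and a closed interval $\mathcal I$ around it, small enough for Lemma 1(iii) and for $\sup_{\mathcal I}\kappa<1$. From now on $V$ and $\Phi$ refer to the uniform measure on $\mathcal V^N$.

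To a configuration $\sigma$ and $s\in\mathcal I$ we attach a *center*. Put $m=m(s)$, $x=s^2m$ and $A=G-s\sigma\sigma^{\sf T}/N$. With $\eta$ acting on rows, define
$$
\hat\sigma^0=\sqrt m\,\sigma,\qquad u^1=A\hat\sigma^0,\qquad \hat\sigma^l=\eta(x\sigma+su^l),\qquad u^{l+1}=A\hat\sigma^l-s(1-m)\hat\sigma^{l-1}. \tag{12}
$$
The center is $\hat\sigma=\hat\sigma^k$, for a large fixed $k$. When $\|G\|_{\rm op}$ is bounded, $\hat\sigma/\sqrt N$ is a Lipschitz function of $\sigma/\sqrt N$, of $s$, and of $G$ in operator norm. The Lipschitz constant depends on $k$ but not on $N$.

**Lemma 4.** For every $\epsilon>0$ there are $k$ and $c$ such that, for each $s\in\mathcal I$, the following holds under the planted law at $s$ with probability at least $1-e^{-cN}$:
$$
\|R(\hat\sigma,\sigma)-m(s)I\|\le\epsilon,\qquad\|R(\hat\sigma,\hat\sigma)-m(s)I\|\le\epsilon, \tag{13}
$$
$$
V\big(\tau,s,R(\hat\sigma,\tau)\big)\ge\phi_*(s)-\epsilon\qquad\text{for every }\tau\in\mathcal V^N. \tag{14}
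$$

*Proof.* Under the planted law $A$ is GOE and independent of $\sigma$. We use the state evolution theorem for matrix-valued iterations with Lipschitz nonlinearities [18]. It states that the empirical law of the rows of $(\sigma,u^1,\dots,u^{k+1})$ converges in probability, with second moments, to the law of $(v,U^1,\dots,U^{k+1})$. The $U^l$ are jointly Gaussian, centered and independent of $v$, and
$$
\mathbb E\,U^{l+1}(U^{l'+1})^{\sf T}=\mathbb E\,S^l(S^{l'})^{\sf T},\qquad S^0=\sqrt m\,v,\quad S^l=\eta(xv+sU^l).
$$
The theorem requires the coefficient of the last term of (12) to be the mean Jacobian $s\,\mathbb E\Gamma$. By induction and (2), $U^l\sim\mathcal N(0,mI)$. So $xv+sU^l$ has the law of $Y_{xI}$, and the mean Jacobian is indeed $s(1-m)I$. This also gives (13) in probability.

By symmetry $\mathbb EU^l(U^{l+1})^{\sf T}=r_lI$. The map $r_l\mapsto r_{l+1}$ fixes $m$. By Gaussian integration by parts its derivative is $s^2\mathbb E\operatorname{tr}(\Gamma\Gamma')/d\in[0,\kappa]$, where $\Gamma,\Gamma'$ are evaluated at the two correlated fields. Hence $0\le m-r_k\le\kappa^{k-1}$. One more integration by parts gives
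$$
\tfrac1N\langle\hat\sigma,A\hat\sigma\rangle\to\mathbb E\,S^k\cdot U^{k+1}+s(1-m)\,\mathbb E\,S^k\cdot S^{k-1}=2sd(1-m)r_k .
$$

Condition on $\sigma$ and on $A\hat\sigma^0,\dots,A\hat\sigma^k$. Let $\Pi$ project onto the orthogonal complement of the columns of $\hat\sigma^0,\dots,\hat\sigma^k$. Each $\hat\sigma^l$ is determined by the earlier products. Gaussian conditioning therefore gives $\Pi A\Pi=\Pi A'\Pi$, with $A'$ an independent GOE matrix.

Take $y=x\sigma+su^k$ and the corresponding product measure $p$ on the variables $\xi=\sigma'-\hat\sigma$, where $\sigma'\in\mathcal V^N$. By Chebyshev's inequality there is a set $B$, independent of $A'$ and with $p(B)\to1$, on which
$$
\|(I-\Pi)\xi\|^2,\quad\langle\xi,A\hat\sigma\rangle,\quad\langle\xi,y\rangle\quad\text{are } o(N),\qquad R(\xi,\xi)=(1-m)I+o(1).
$$
On $B$ we thus have $R(\sigma',\sigma)=mI+o(1)$, $R(\sigma',\sigma')=I+o(1)$ and $X_A(\xi)=X_{A'}(\xi)+o(N)$. Let $L_s'$ be defined with $A'$ in place of $G$. Uniformly on $B$, up to $o(1)$,
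$$
\frac1N\log\frac{q^{-N}}{p(\xi)}=\psi(xI)-\frac{xd}2,
$$
$$
\frac1N\log\frac{L_s(\sigma')}{L'_s(\xi)}=s^2d\Big[(1-m)r_k+\frac{m^2}2-\frac14+\frac{(1-m)^2}4\Big].
$$
The right sides add up to $\phi_*(s)-s^2d(1-m)(m-r_k)$. This exceeds $\phi_*(s)-\epsilon/4$ for large $k$, uniformly on $\mathcal I$.

By (3) and Lemma 1(ii),
$$
\psi_x(\Lambda)-\frac{\|\Lambda\|^2}{4s^2}=\phi_s(mI+\Lambda/s^2)-\phi_s(mI)<0\qquad(\Lambda\ne0).
$$
So Lemma 3 applies to $A'$ with $\omega=\mathbf 1_B$. It gives $\log\int_BL_s'\,dp=o(N)$, and a vanishing two-replica overlap under the corresponding Gibbs measure $\pi$.

For any $\tau$, bounding the operator norm of the second moment matrix of $\xi$ by its Frobenius norm gives
$$
\pi\big[\|R(\xi,\tau)\|^2\big]\le K\big(\pi^{\otimes2}\big[\|R(\xi,\xi')\|^2\big]\big)^{1/2}\to0 .
$$
This bound is uniform in $\tau$, so $\tau$ may depend on the disorder. The penalty in $V(\tau,s,R(\hat\sigma,\tau))$ is $8dN\|R(\xi,\tau)\|$. By Jensen's inequality it costs only $o(N)$. This proves (14) in probability, with $\epsilon/2$ in place of $\epsilon$.

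It remains to improve the probability. Consider the two norms in (13) and the minimum over $\tau$ in (14). On $\|A\|_{\rm op}\le3$ they are Lipschitz functions of $(\sigma/\sqrt N,A)$, and they are invariant under relabeling the sites. Given $\sigma$, they concentrate exponentially by Gaussian concentration. Their conditional medians depend on $\sigma$ only through the state frequencies, and do so uniformly continuously. The frequencies also concentrate exponentially. All constants are uniform on $\mathcal I$. ∎

### Equilibrium configurations cannot change their temperature

Lemma 4 says that a state in equilibrium at $s$ has weight at least $e^{N\phi_*(s)}$. By Lemma 2, a change of temperature can raise the weight near a given configuration only at second order. But $\phi_*$ changes at first order. We now turn this mismatch into a barrier.

**Proposition 5.** Let $\beta$ be regular, $m=m(\beta)$, and $\rho>0$ small. There are $\epsilon,c>0$ such that, with overwhelming probability, there is a set $\mathcal B$ of configurations with
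$$
\sup_{s\ge0}\mu_s(\mathcal B)\le e^{-cN}
$$
and the following property. Let $\sigma^0,\sigma^1,\dots$ be any path of single spin flips that avoids $\mathcal B$ and has $|b(\sigma^0)-\beta|\le\epsilon/2$. Then there is a matrix $\hat\sigma$ with $\|R(\hat\sigma,\hat\sigma)-mI\|\le\rho$ such that, for all $l$,
$$
|b(\sigma^l)-\beta|\le\rho,\qquad\|R(\hat\sigma,\sigma^l)-mI\|\le\rho .
$$

*Proof.* Take $\rho$ so small that $[\beta-2\rho,\beta+2\rho]\subset\mathcal I$. Consider the inequalities
$$
\phi_*(s')\le\Phi_s(R)+K(s-s')^2+2\epsilon,\qquad
\phi_*(s)\le\Phi_{s'}(R')+K(s-s')^2+2\epsilon, \tag{15}
$$
where $|s-\beta|\le\epsilon$ and
$$
\Delta:=\max\{|s'-\beta|,\|R-mI\|,\|R'-mI\|\}\le\rho .
$$

Suppose first that $\epsilon=0$. By (5) and Lemma 1(iii), $\Phi_\beta(R)\le\phi_*(\beta)$ and $\Phi_{s'}(R')\le\phi_*(s')$. Hence $|\phi_*(s')-\phi_*(\beta)|\le K(s'-\beta)^2$. Since $\phi_*'(\beta)>0$ and $\rho$ is small, $s'=\beta$. The equality cases in Lemmas 1 and 2 then give $R=R'=mI$. By compactness, for all sufficiently small $\epsilon>0$,
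$$
\text{(15) and }\Delta\le\rho\quad\text{imply}\quad\Delta<\rho/2. \tag{16}
$$

Fix such an $\epsilon$, much smaller than $\rho$, and take $k$ from Lemma 4. Put a grid of small fixed spacing $h$ on $\mathcal I$. For $b(\sigma)\in\mathcal I$ let $s(\sigma)$ be the nearest grid point. Call $\sigma$ *good* if (13), (14) and (4) hold with $s=s(\sigma)$, with reference configuration $\sigma$ and all $s'\in\mathcal I$ in (4). Let $\mathcal B$ consist of the configurations with $b(\sigma)\in\mathcal I$ that are not good.

*The weight of $\mathcal B$.* By Lemmas 2 and 4 and the definition of the planted law,
$$
\mathbb E\sum_{\sigma\in\mathcal B}q^{-N}L_{s(\sigma)}(\sigma)\le Kh^{-1}e^{-c_1N}, \tag{17}
$$
where $c_1$ does not depend on $h$.

For every $s''\ge0$ we have $\mu_{s''}(\sigma)\le1/n(\sigma)$, where $n(\sigma)$ counts the configurations $\tau$ with $b(\tau)\ge b(\sigma)$. Let $s=s(\sigma)$. By (7), with overwhelming probability $\mu_{s+2h}$ gives mass at least $1/2$ to the configurations with $|b-s-2h|\le h$. All of them are counted by $n(\sigma)$. By (6) and Lemma 3, each has mass at most $q^{-N}e^{N(ds^2/4+Kh)}$.

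Equation (6) also gives $L_s(\sigma)\ge e^{N(ds^2/4-Kh)}$. Together these bounds show that
$$
\sup_{s''\ge0}\mu_{s''}(\sigma)\le e^{KhN}q^{-N}L_{s(\sigma)}(\sigma).
$$
Choose $h$ small compared with $c_1$. Then (17) and Markov's inequality give the bound on $\mathcal B$.

*The path.* Let $s_l=s(\sigma^l)$, and let $\hat\sigma_l$ be the center of $(\sigma^l,s_l)$. Let $\Delta_l$ be the value of $\Delta$ for
$$
s'=s_l,\qquad R=R(\hat\sigma_l,\sigma^0),\qquad R'=R(\hat\sigma_0,\sigma^l).
$$
If $\sigma^0$ and $\sigma^l$ are good, then (14) for $\sigma^l$ and (4) for $\sigma^0$ give
$$
\phi_*(s_l)-\epsilon\le V(\sigma^0,s_l,R)\le\Phi_{s_0}(R)+K(s_l-s_0)^2+\epsilon .
$$
This is the first inequality in (15), with $s=s_0$. Exchanging the roles of the two configurations gives the second.

By (13), $\Delta_0<\rho/2$. The center is Lipschitz, so one flip changes $\Delta_l$ by at most $K_k(h+N^{-1/2})$. This is less than $\rho/2$ if $h$ is small. Thus $\Delta_l<\rho/2$ implies that $b(\sigma^{l+1})\in\mathcal I$, that $\sigma^{l+1}$ is good, and that $\Delta_{l+1}<\rho$. By (16), $\Delta_{l+1}<\rho/2$. Induction proves the claim, with $\hat\sigma=\hat\sigma_0$. ∎

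### Consequences for parallel tempering

Consider a run of size at most $\mathcal T$. At all times the configuration at level $j$ has law $\mu_{\beta_j}$. By reversibility of the flips, they enter a set $\mathcal S$ at mean rate at most $N\mu_{\beta_j}(\mathcal S)$. Counting also the start and the exchange steps, level $j$ ever holds a configuration in $\mathcal S$ with probability at most $(N+2)\mathcal T\mu_{\beta_j}(\mathcal S)$.

We apply this bound to three sets:

- $\mathcal B$, at every level;
- $\{b\ge\beta-\rho\}$, at the levels with $\beta_j\le\beta-2\rho$;
- $\{b\le\beta+\rho\}$, at the levels with $\beta_j\ge\beta+2\rho$.

The last two sets have exponentially small mass by (7), since $b$ is stochastically increasing in the inverse temperature. If $\mathcal T\le e^{cN}$ with $c$ small, then with overwhelming probability none of these sets is ever visited at the levels indicated.

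Exchanges do not alter the configuration of a replica. Each replica therefore follows a path of single spin flips that avoids $\mathcal B$, and Proposition 5 applies both forwards and backwards in time. A replica that has $|b-\beta|\le\epsilon/2$ at one instant has $|b-\beta|\le\rho$ during the entire run.

For (c), choose a regular $\beta$ and a small $\rho$ with $\beta'\le\beta-2\rho$ and $\beta+2\rho\le\beta''$. A replica that visits both sides has $b<\beta-\rho$ at one time and $b>\beta+\rho$ at another. Since $b$ moves in steps of size $O(N^{-1/2})$, it passes within $\epsilon/2$ of $\beta$. This is a contradiction.

For (b), the replica that starts at $\beta$ has $|b-\beta|\le\epsilon/2$ initially, by (7). Its time average $\sigma_{\rm av}=t^{-1}\int_0^t\sigma(t')\,dt'$ then satisfies $\langle\hat\sigma,\sigma_{\rm av}\rangle\ge Nd(m-\rho)$, while $\|\hat\sigma\|^2\le Nd(m+\rho)$. By the Cauchy–Schwarz inequality,
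$$
\bar C(t)=\frac{\|\sigma_{\rm av}\|^2}{Nd}\ge\frac{(m-\rho)^2}{m+\rho}\ge m-3\rho .
$$
Take $\rho\le\delta/3$.

Finally, (a) gives $T_{g,PT}\le T_d$. There are regular temperatures arbitrarily close below $T_d$, so (b) gives the reverse inequality. ∎

## 5 Summary

For the fully connected Potts glass with $q\ge5$, the glass transition of parallel tempering anticipated in Ref. [2] exists and lies exactly at $T_d$. In the thermodynamic limit it does not depend on the ladder, the number of replicas or the exchange time. Above $T_d$, the spin autocorrelation decays in a bounded number of sweeps without tempering. Below $T_d$, round trips to the liquid are exponentially rare. In the interval $(\beta_d,\beta_c)$, apart from finitely many temperatures, the best tempering scheme has the same plateau $m(\beta)$ as the Metropolis dynamics. The reason is that a path of equilibrium configurations must keep the statistical weight of its state, whereas the weight of an equilibrium state changes with temperature.

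These statements are asymptotic, and we have not estimated the constants $c$. They are consistent with the speedup measured in Ref. [2] at $N=320$, but they show that the round trips behind it become exponentially rare as $N$ grows.

Several questions remain open. For $\beta>\beta_c$ we control round trips but not the autocorrelation itself. We have not treated the approach to equilibrium from an arbitrary start, and we have not compared the exponential escape rates of PT and of the Metropolis dynamics. Nothing here is proved for silica or Lennard-Jones liquids.
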